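# The threshold between collapse and expansion near the Nariai spacetime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study solutions of Einstein's vacuum equations with a positive cosmological constant which start near the Nariai spacetime and have one spacelike Killing field. We prove that a Lipschitz function of the initial data decides between global collapse and de Sitter-like expansion. The solutions on its zero set converge to a rotating Nariai spacetime, and we describe their damped oscillations. Critical behaviour of this kind had previously been observed numerically under Gowdy symmetry. We also obtain the critical exponent and determine the fate of the data used in that numerical work.

## 1 Introduction

The *Nariai spacetime* [1] is the metric

$$-dt^2+\cosh^2t\,d\rho^2+\sigma \tag{1.1}$$

on $\mathbb R\times\mathbb S^1\times\mathbb S^2$, where $\sigma$ is the round unit metric. It solves $\mathrm{Ric}(g)=g$, the vacuum equations with $\Lambda=1$. Only its circle factor expands, so it is an exception to the cosmic no-hair picture [2]. Beyer [3] proved that it separates collapse from expansion among homogeneous models; see also Fajman and Kröncke [4].

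For inhomogeneous vacuum models the evidence is numerical. Following [5], Beyer, Escobar and Frauendiener [6] evolved a family of Gowdy-symmetric data with parameters $(\epsilon,C,\ell)$. They reported that one value of $C$ separates global collapse from global expansion, and that the critical solutions oscillate and stay Nariai-like. They asked whether cosmological black holes can form when only a $\mathrm U(1)$ symmetry is imposed. The recent rigorous work we know of on extremal thresholds [7] and on the formation of Nariai regions [8] assumes spherical symmetry and matter.

Here we determine the nonlinear dynamics near (1.1), assuming only invariance along the circle. The data of [6] turn out to live in general on a twisted circle bundle, so we include these.

Let $\Sigma\to\mathbb S^2$ be a circle bundle with a connection form $\alpha$ such that $d\alpha=2q_0\,\mathrm{vol}_\sigma$. If $q_0=0$, then $\Sigma=\mathbb S^1\times\mathbb S^2$ and $\alpha=d\rho$. The form $\alpha$ splits invariant tensors into tensors on $\mathbb S^2$, which lets us compare data on different bundles. Fix a sufficiently large even integer $s\ge10$. Let $\mathcal D_r$ be the set of smooth invariant solutions $d=(\mathbf g,k,q_0)$ of the vacuum constraints with

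$$\|\mathbf g-\alpha^2-\sigma\|_{H^{s+1}}+\|k\|_{H^s}+|q_0|\le r .$$

Our convention is $k=\frac12\partial_t\mathbf g$. With $\langle\cdot\rangle$ the mean over $\mathbb S^2$ and $\mathrm{tr}_\sigma$ the trace of the $\mathbb S^2$-block, set

$$\mathcal Z_0(d)=\tfrac14\langle\mathrm{tr}_\sigma(\mathbf g-\sigma)\rangle+\tfrac12\langle\mathrm{tr}_\sigma k\rangle. \tag{1.2}$$

A maximal development *collapses* if the future timelike curves from $\Sigma$ have uniformly bounded length. It *expands* if it is future causally geodesically complete and asymptotically de Sitter, with a smooth compact conformal boundary when $q_0=0$.

**Result 1.** *For each $\eta\in(0,1)$ and all sufficiently small $r$ there is a function $\mathcal Z:\mathcal D_r\to\mathbb R$ such that $\mathcal Z-\mathcal Z_0$ vanishes at the Nariai data and has Lipschitz constant $O(r)$. With $Z=\mathcal Z+iq_0$ the following holds.*

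1. *If $\mathcal Z>-(\sqrt3-\eta)|q_0|$, the development expands.*
2. *If $\mathcal Z<-(\sqrt3+\eta)|q_0|$, the development collapses.*
3. *If $Z=0$, the development is critical, as described in Result 2.*
4. *If $Z\ne0$, the solution stays near (1.1) until a time $T$ with $|T-\log(2\delta_0/|Z|)|\le\eta$, where $\delta_0$ is an absolute constant. The data at time $T$ are $\eta$-close to those of the extremal Taub–NUT–de Sitter metric (2.2) at $z=\delta_0Z/|Z|$.*

On $\mathbb S^1\times\mathbb S^2$ this is a complete trichotomy according to the sign of $\mathcal Z$. Collapse and expansion never coexist, which answers the question of [6] negatively for small data. By item 4 the circle is stretched by a factor comparable to $|Z|^{-1}$ before the solution departs, so the critical exponent is $1$. We also show that in the conformal method every small choice of conformal data has exactly one small critical mean curvature.

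The rotating Nariai metrics $g_J$, $J\in\mathbb R^3$, are given in (2.3). Let $\mathrm{Kr}$ be the Kretschmann scalar and put $\nu_l=\sqrt{l(l+1)-9/4}$.

**Result 2.** *If $Z=0$, the development is future causally geodesically complete. There are $J=O(r)$ and $\gamma=\frac12-O(|J|)$ such that, in the gauge and frame of Section 2,*

$$\|g-g_J\|_{H^{s+1}}+\|\dot g\|_{H^s}=O(re^{-\gamma t}). \tag{1.3}$$

*There are spherical harmonics $A_l,B_l$ of degree $l$ such that, uniformly on $\mathbb S^2$,*

$$\mathrm{Kr}(g)=\mathrm{Kr}(g_J)+e^{-t/2}\sum_{l\ge2}(A_l\cos\nu_lt+B_l\sin\nu_lt)+O\big(re^{-3t/4}+r|J|(1+t)e^{-\gamma t}\big). \tag{1.4}$$

*Up to $O(r^2)$, $(A_l,B_l)$ is an invertible linear image of the degree-$l$ part of the linearized Gauss curvature of the spheres and its time derivative at $t=0$. If the data are invariant under $\rho\mapsto-\rho$, then $J=0$.*

All critical solutions violate cosmic no-hair, since $\mathrm{Kr}$ stays near $8$ while the de Sitter value is $8/3$. The oscillations are damped, and $\nu_l$ replaces the heuristic frequency $\sqrt{l(l+1)-2}$ of [6]. The limiting spheres need not be round.

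**Result 3.** *Fix $\ell\ge2$ and $\eta>0$. With $\lambda=\ell(\ell+1)$, set*

$$c_\ell=\frac{\pi^{3/2}\,\nu_\ell\,(\lambda-2)}{4\lambda\sinh(\pi\nu_\ell)\,|\Gamma(\frac34+\frac i2\nu_\ell)|^4},\qquad \mathcal I=\Big[-\frac{\sqrt3-1}2,\ \frac{\sqrt3+1}2\Big]. \tag{1.5}$$

*Consider the data of [6] with $|\epsilon|,|C|$ sufficiently small. Suppose $\epsilon\ne0$ and $C/(c_\ell\epsilon^2)$ has distance at least $\eta$ from the endpoints of $\mathcal I$. Then the development collapses if $C/(c_\ell\epsilon^2)\in\mathcal I$ and expands otherwise. If $\epsilon=0\ne C$, it expands.*

So this family collapses in a bounded window of $C$, and Result 1 of [6] does not hold as stated. Our calculation also explains what was observed there. The growing part of the area changes sign at $C=-c_\ell\epsilon^2+o(\epsilon^2)$, and (1.5) gives $c_2\approx0.098$. The tuned value reported in [6] is $-0.0976\,\epsilon^2$, whereas the heuristic estimate there is $-0.14\,\epsilon^2$.

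Our results concern small data, and we do not prove curvature blow-up in the collapsing case. For $q_0\neq0$ two thin sectors of $Z$ are left open. For $J\ne0$, (1.4) resolves the oscillations only while $|J|t\ll1$.

Several ingredients are known. The $\nu_l$ are the linear quasinormal frequencies [9], and the growing mode is the dilaton of near-Nariai gravity [10]. We use constraint damping [11] and a gauge adapted to a family of final states, as in Hintz and Vasy [12]. The analysis near the threshold is of the type familiar from dispersive equations [13]. The combination of Cauchy stability with a singularity theorem appears in [4, 14].

Section 2 formulates the equations. Section 3 contains the mode analysis and the proofs, and the Appendix proves the energy estimate.

## 2 Setup: Formulation of Einstein's equations

### 2.1 Einstein's vacuum equations for U(1) symmetry

**Choice of frame.** Put $\vartheta=\cosh t\,\alpha$, $\bar g=-dt^2+\vartheta^2+\sigma$ and $g=\bar g+u$. The indices $0,1$ refer to $dt,\vartheta$, with dual vectors $e_0,e_1$. Capital indices refer to $\mathbb S^2$, with connection $\nabla_A$. A dot differentiates components. With $\kappa=e^{-2t}$, $H=\tanh t=(1-\kappa)/(1+\kappa)$ and $q=q_0\cosh t$,

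$$d\vartheta=H\,dt\wedge\vartheta+2q\,\mathrm{vol}_\sigma,\qquad \dot H=1-H^2,\qquad\dot q=Hq. \tag{2.1}$$

Einstein's equations thus become a system on $\mathbb R\times\mathbb S^2$ whose coefficients are smooth in $(\kappa,q)$. Setting $\kappa=0$, that is $\vartheta=e^t\alpha$, gives an autonomous *limit problem*. The group $\mathrm O(3)$ acts on the system, and reflections reverse the sign of $q$.

**Explicit solutions of the limit problem.** The Taub–NUT–de Sitter metrics [15] are $-f^{-1}dR^2+f\alpha^2+(R^2+n^2)\sigma$, where $d\alpha=2n\,\mathrm{vol}_\sigma$ and

$$3(R^2+n^2)f=R^4+(6n^2-3)R^2+6mR+3n^2-3n^4 .$$

For $n=\sin\beta$ and $3m=\cos3\beta$, the right side equals $(R-\cos\beta)^2(R^2+2R\cos\beta+3n^2)$. Substituting $R=\cos\beta+e^t$ and $z=e^{t+i\beta}$ gives

$$g^z=-\Phi^{-1}dt^2+\Phi\,\vartheta^2+|1+z|^2\sigma,\qquad\Phi=\frac{|z+2|^2-1}{3|1+z|^2},\qquad \dot z=z,\quad q=\mathrm{Im}\,z. \tag{2.2}$$

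For real $z$ this is the extremal Schwarzschild–de Sitter metric.

Next take polar coordinates about $J\in\mathbb R^3$ and put $y=|J|\cos\theta$. Let $p$ be the root near $1$ of $p^4-(1-|J|^2/3)p^2+|J|^2=0$. Set

$$D=2p^2-1+\frac{|J|^2}3,\qquad v(y)=\frac{p^2+y^2}{1+y^2/3},\qquad v_*=v(|J|).$$

The rotating Nariai metrics [16] are

$$\frac{p^2+y^2}D(-dt^2+b^2d\rho^2)+v\,d\theta^2+\frac{\sin^2\theta}v\Big(v_*d\varphi+\frac{2p|J|}D\,\dot b\,d\rho\Big)^2. \tag{2.3}$$

Here $b(t)$ is any positive solution of $\ddot b=b$. All choices are locally isometric, because $d(\dot b\,d\rho)$ is the area form of $-dt^2+b^2d\rho^2$. We write $g_J$ for the choice $b=e^t$. Its components do not depend on $t$.

These components are smooth in $J$, also at $J=0$. Indeed, $y=J\cdot x$ and $\mathsf j=|J|\sin^2\theta\,d\varphi=(J\times x)^\flat$ are linear in $J$. Moreover $d\theta^2=dy^2/(|J|^2-y^2)$, and $v-v_*$ is divisible by $|J|^2-y^2$.

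Write $u^z=g^z-\bar g$ and $u_J=g_J-\bar g$. To first order,

$$u^z\simeq\mathrm{Re}\,z\,(-\tfrac23dt^2-\tfrac23\vartheta^2+2\sigma),\qquad (u_J)_{1A}\simeq2\mathsf j_A, \tag{2.4}$$

and the other components of $u_J$ vanish.

**The linearized equations.** Linearize at $u=0$, $q=0$. The term linear in $q$ is a rotation-invariant symmetric tensor which is odd under reflections, so it vanishes. Put $KX=\mathcal L_X\bar g$ and $Bh=\mathrm{div}(h-\frac12\bar g\,\mathrm{tr}\,h)$. The standard formulas are

$$2D(\mathrm{Ric}-g)h=Ph+KBh,\qquad BK=-P_1, \tag{2.5}$$

where $Ph_{\mu\nu}=-\Box h_{\mu\nu}-2R_{\mu\alpha\nu\beta}h^{\alpha\beta}$ and $P_1=-\Box-1$.

Consider a component of boost weight $\mathsf w$ and spin weight $\mathsf s$. The operator $L=-\nabla^A\nabla_A+\mathsf s^2$ equals $l(l+1)$ on harmonics of degree $l$. Since $\bar\nabla_{e_1}(e_0\pm e_1)=\pm H(e_0\pm e_1)$, we have

$$-\Box=\partial_t^2+H\partial_t-\mathsf w^2H^2+L-\mathsf s^2 .$$

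The curvature term in $P$ is $-2$, $0$ and $2$ on pure traces, mixed components and trace-free blocks respectively. In each case it equals $\mathsf w^2+\mathsf s^2-2$. For one-forms $\mathsf w^2+\mathsf s^2=1$. Hence $P$ and $P_1$ both act as

$$\partial_t^2+H\partial_t+L-2+\mathsf w^2(1-H^2). \tag{2.6}$$

We need one further identity. For $g=g_2+R^2\sigma$, the $g_2$-block of $G+g$ is

$$-2R^{-1}\nabla^2R+\big(2R^{-1}\Box R+R^{-2}(|dR|^2-1)+1\big)g_2 .$$

Averaging over $\mathbb S^2$ commutes with linearization. So for every $h$ and every $\kappa$,

$$\big\langle(D(G+g)h)_{11}\big\rangle=-2(\ddot a-a),\qquad a=a(h):=\tfrac14\langle\mathrm{tr}_\sigma h\rangle. \tag{2.7}$$

### 2.2 Formulation of the evolution equations

**Damping terms.** For $l\le1$, (2.6) has spurious non-decaying modes. We remove them with two finite-rank operators. At $\kappa=0$, for $X=X^0e_0+X^1e_1+Y$, the tensor $h=KX$ has components

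$$\begin{gathered}h_{00}=-2\dot X^0,\quad h_{01}=\dot X^1-X^1,\quad h_{11}=2X^0,\\ h_{0A}=\dot Y_A-\nabla_AX^0,\quad h_{1A}=\nabla_AX^1,\quad h_{AB}=2\nabla_{(A}Y_{B)}.\end{gathered} \tag{2.8}$$

The divergence of a symmetric tensor $S$ has components

$$\begin{aligned}(\mathrm{div}S)_0&=-\dot S_{00}-S_{00}-S_{11}+\nabla^AS_{0A},\\(\mathrm{div}S)_1&=-\dot S_{01}-2S_{01}+\nabla^AS_{1A},\\(\mathrm{div}S)_A&=-\dot S_{0A}-S_{0A}+\nabla^BS_{AB}.\end{aligned} \tag{2.9}$$

We identify vectors with one-forms by $\bar g$. Let $E$ and $F$ vanish on degrees $l\ge2$. Define

$$Eh=\begin{cases}(2h_{11}-h_{00}+\frac16\mathrm{tr}_\sigma h)\,e_0,&l=0,\\[2pt](h_{11}-h_{00})e_0+2(h_{01}-\nabla^Ah_{1A})e_1+\mathrm{grad}\,(h_{11}-\nabla^Ah_{0A}-\frac12\mathrm{tr}_\sigma h),&l=1.\end{cases} \tag{2.10}$$

For a one-form $\Upsilon$ of degree $l\le1$, let $F\Upsilon$ be the trace reverse of the tensor $S$ with

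$$S_{0\mu}=-2\Upsilon_\mu,\quad S_{AB}=0,\quad S_{1A}=\nabla_A\Upsilon_1,\quad S_{11}=\begin{cases}-2\Upsilon_0,&l=0,\\-2\nabla^A\Upsilon_A,&l=1.\end{cases} \tag{2.11}$$

**The gauge source.** Let $\mathsf V(g)_\mu=g^{\alpha\beta}(\bar\nabla_\alpha g_{\beta\mu}-\frac12\bar\nabla_\mu g_{\alpha\beta})$. Its linearization is $B$. We choose a source $\Theta=\Theta_1+\Theta_2$ which puts both explicit families in gauge.

- Given small $(u,q)$, determine $z$ by $a(u^z)=a(u)$ and $\mathrm{Im}\,z=q$. Set $\Theta_1(u,q)=\mathsf V(g^z)-Eu^z$.
- Determine $J$ by requiring that $(u_J)_{1A}$ and $u_{1A}$ have the same projection onto the Killing forms of $\sigma$. Set $\Theta_2(u)=\mathsf V(g_J)-Eu_J-\Theta_1(u_J,0)$.

Both right sides are computed at $\kappa=0$, and both parameters exist by (2.4). By (2.9) and (2.10), $B$ and $E$ annihilate the first variations (2.4). Hence $\Theta$ vanishes to second order.

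**The evolution system.** With $\Upsilon=\mathsf V(g)-Eu-\Theta(u,q)$, we solve

$$2(\mathrm{Ric}(g)-g)-\mathcal L_{\Upsilon^\sharp}g+F\Upsilon=0, \tag{2.12}$$

where $\sharp$ refers to $g$. The principal part is $-g^{\alpha\beta}\bar\nabla_\alpha\bar\nabla_\beta u$. The nonlocal terms involve finitely many harmonic coefficients of $u$ and $\dot u$. The usual local existence and continuation theory for quasilinear wave systems [14] therefore applies.

Put $U=(u,\dot u,q)\in X^n=H^{n+1}\times H^n\times\mathbb R$, with norm $\|\cdot\|_n$, and $\|\cdot\|=\|\cdot\|_s$. Dividing (2.12) by $-g^{00}$ gives

$$\dot U=\mathcal F(\kappa,U)=\mathcal AU+Q(u)U+f(\kappa,U). \tag{2.13}$$

Here $\mathcal A$ is the linearization at $\kappa=0$, $U=0$, and

$$Q(u)(h,h',q)=(0,\ \mathsf b^A(u)\nabla_Ah'+\mathsf c^{AB}(u)\nabla_A\nabla_Bh,\ 0).$$

The coefficients $\mathsf b,\mathsf c$ are smooth pointwise functions of $u$ which vanish at $u=0$. For $n\ge4$ the map $f:[0,1]\times X^n\to X^n$ is smooth near $U=0$, with $f(\kappa,0)=0$ and $D_Uf(0,0)=0$.

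By construction, $U_J=(u_J,0,0)$ and $U^z=(u^z,\dot u^z,\mathrm{Im}\,z)$ with $\dot z=z$ solve (2.13) for $\kappa=0$. The system is equivariant under $\mathrm O(3)$ and under $\rho\mapsto-\rho$.

### 2.3 Constraints and initial data

Given $d\in\mathcal D_r$, take unit lapse and zero shift at $t=0$. Determine $\dot u_{0\mu}$ algebraically from $\Upsilon=0$. Then $U(0)$ depends smoothly on $d$, and $\|U(0)\|\lesssim r$.

The constraints give $\dot\Upsilon=0$ at $t=0$. The Bianchi identity applied to (2.12) gives a linear homogeneous wave equation for $\Upsilon$, in which $F$ contributes lower-order terms. An energy estimate yields $\Upsilon\equiv0$. Thus $\mathrm{Ric}(g)=g$.

Data are supplied by the conformal method. Let $\mathbf g_0$ be an invariant metric near $d\rho^2+\sigma$. Let $k_0$ be a small invariant transverse traceless tensor and $\tau$ a small constant. Then $\mathbf g=\phi^4\mathbf g_0$ and $k=\phi^{-2}k_0+\tau\mathbf g$ solve the constraints if

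$$-8\Delta_{\mathbf g_0}\phi+R(\mathbf g_0)\phi=(2-6\tau^2)\phi^5+|k_0|^2\phi^{-7}. \tag{2.14}$$

The linearization at the Nariai data is $-8(\Delta_\sigma+1)$, which is invertible on functions on $\mathbb S^2$. So (2.14) has a unique invariant solution near $1$, and it depends smoothly on $(\mathbf g_0,k_0,\tau)$.

## 3 Analysis and results

### 3.1 Mode analysis

**Lemma 1.** *There is an $\mathcal A$-invariant splitting $X^n=X_+\oplus X_0\oplus X_-$ with the following properties.*

- *$X_+$ is the two-dimensional tangent space of $z\mapsto U^z$ at $0$, and $\mathcal A=1$ on it.*
- *$X_0$ is the three-dimensional tangent space of $J\mapsto U_J$ at $0$, and $\mathcal A=0$ on it.*
- *$X_-$ consists of all modes with $l\ge2$, which obey $\ddot h+\dot h+(L-2)h=0$, and a finite-dimensional space with eigenvalues $-1$ and $-2$.*

*Proof.* The linearized system consists of $\dot q=q$ and $\tilde Ph=0$, where

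$$\tilde P=P+KB-\tilde K\tilde B,\qquad\tilde K=K-F,\qquad\tilde B=B-E.$$

For $l\ge2$ we have $\tilde P=P$. For $l\le1$, replace $\partial_t$ by a number $\mu$. Then $P$ and $P_1$ are the scalar $\pi_l=\mu^2+\mu+l(l+1)-2$.

The spaces of symmetric tensors and of one-forms have dimensions $4$ and $2$ for $l=0$, and $24$ and $12$ for $l=1$. The block matrices $(K,\tilde K)$ and $\binom B{-\tilde B}$ are therefore square. Using $\det(\pi_l+M_1M_2)=\det(\pi_l+M_2M_1)$ and $BK=-\pi_l$, we obtain

$$\det\tilde P=\det\begin{pmatrix}0&B\tilde K\\-\tilde BK&\pi_l-\tilde B\tilde K\end{pmatrix}=\det(B\tilde K)\det(\tilde BK).$$

By (2.9) and (2.11), $-B\tilde K=\pi_l+BF=(\mu+1)(\mu+2)$ on all components.

By (2.8) and (2.10), $-\tilde BK=\pi_l+EK$ is diagonal and also equals $(\mu+1)(\mu+2)$, with two exceptions. On $X^1$ with $l=0$ it is $(\mu-1)(\mu+2)$. On the Killing fields of $\sigma$ it is $\mu(\mu+1)$.

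So $\det\tilde P$ has a simple root at $1$ and a triple root at $0$, and all other roots are $-1$ or $-2$. The variable $q$ adds a second eigenvalue $1$. Differentiating the explicit solutions provides five independent eigenvectors for these five eigenvalues. ∎

We denote the projections by $\Pi_+,\Pi_0,\Pi_-$.

**Lemma 2.** *Let $n\in\{4,s\}$, and let $U$ be a solution of (2.13) with $\|U\|$ small. There are norms $N$ on $X_-$, depending on $u(t)$ and uniformly equivalent to $\|\cdot\|_n$, such that every smooth solution of $\dot Y=\mathcal AY+Q(u)Y+\mathcal G$ satisfies*

$$\max\Big\{\big(\tfrac d{dt}+\tfrac12\big)N(\Pi_-Y),\ |\Pi_0\dot Y|,\ |\Pi_+(\dot Y-Y)|\Big\}\lesssim\|U\|\,\|Y\|_n+\|\mathcal G\|_n .$$

The proof is in the Appendix.

### 3.2 The dynamics near the Nariai solution

By Lemma 1 and the inverse function theorem, every small $U$ has a unique decomposition

$$U=U_J+U^z+W,\qquad W\in X_-. \tag{3.1}$$

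The parameters $(J,z)$ are smooth functions of $(\Pi_++\Pi_0)U$, and $\mathrm{Im}\,z=q$. Put $w=N(W)$, with $n=s$, and

$$\mathcal R=\|U\|w+|J||z|+\kappa\|U\|.$$

Let $S=U_J+U^z$. The defect $\mathcal F(0,S)-D_zS\cdot z$ vanishes when $J=0$ and when $z=0$, so it is $O(|J||z|)$. Since $S$ is smooth on $\mathbb S^2$, subtracting $\mathcal F(0,S)$ from (2.13) loses no derivative:

$$DS\cdot(\dot J,\dot z-z)+\dot W=\mathcal AW+Q(u)W+\mathcal G,\qquad\|\mathcal G\|\lesssim\mathcal R.$$

We apply $\Pi_++\Pi_0$ first and then Lemma 2. This gives

$$|\dot J|+|\dot z-z|\lesssim\mathcal R,\qquad \dot w+\tfrac12w\lesssim\mathcal R. \tag{3.2}$$

**Lemma 3.** *There are $\delta_0,c_1>0$ such that, for small $r$, the solution exists up to the first time $T\le\infty$ at which $|z|=\delta_0$. Up to that time,*

$$|J|+w+\int_0^t(w+\mathcal R)\lesssim r,\qquad\int_0^t|z|\lesssim|z(t)|+r,\qquad|\dot z-z|\le c_1r,\qquad\|U\|\lesssim re^{5t/4}.$$

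*Proof.* Work on the maximal interval on which $|z|<\delta_0$ and $|J|+w<\delta_0$. Apply Lemma 2 with $Y=U$. The sum of the norms of the three projections grows at a rate at most $1+O(\delta_0+\kappa)$. For small $\delta_0$ this gives $\|U\|\lesssim re^{5t/4}$, and hence $\kappa\|U\|\lesssim re^{-3t/4}$.

Let $I(t)=\int_0^t\mathcal R$. Integrating (3.2) yields

$$\sup_{[0,t]}|J|+w+\int_0^tw\lesssim r+I,\qquad\int_0^t|z|\lesssim|z(t)|+I.$$

Therefore

$$I\lesssim\delta_0\int_0^tw+(\delta_0+I)\sup_{[0,t]}|J|+r\lesssim\delta_0(r+I)+r .$$

For small $\delta_0$ we get $I\lesssim r$. So $|J|+w\lesssim r$, which improves the assumed bound, and $\mathcal R\lesssim r$. ∎

These bounds allow the growth rate of $z$ to differ from $1$ by $O(|J|)$. Over the long time $T$ that would spoil the critical exponent. The next lemma shows that the rate is exactly $1$. Write $V=U-U_J$, with $J$ as in (3.1).

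**Lemma 4.** *There are smooth functions $\zeta(U)$ and $R(\kappa,U)$ near $0\in X^4$ such that $\zeta(0)=0$, $D\zeta(0)=a+\dot a$, and*

$$\dot\zeta-\zeta=R \tag{3.3}$$

*along all vacuum solutions of (2.13). They satisfy $|R|\lesssim\|V\|_4^2+\kappa\|U\|_4^2$ and*

$$|R(\kappa,U)-R(\kappa,U')|\lesssim\big(\|V\|_4+\|V'\|_4+\kappa(\|U\|_4+\|U'\|_4)\big)\|U-U'\|_4 .$$

*Proof.* Let $\mathsf G_J$ be the linearization of $G+g$ at $g_J$. It is formally self-adjoint. Take $b=e^t+\beta e^{-t}$ in (2.3) and differentiate at $\beta=0$. This gives a solution $e^{-2t}h_J$ of the linearized equations, where $h_J$ has time-independent components and $h_0=2\vartheta^2$.

The volume form of $g_J$ is $e^t\,dt\,d\rho\,d\mu_J$ for a measure $d\mu_J$ on $\mathbb S^2$. Put $m_J(S)=-\frac1{16\pi}\int\langle h_J,S\rangle_{g_J}\,d\mu_J$. Green's identity provides linear functionals $\Omega_J$, smooth in $J$, such that

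$$m_J(\mathsf G_Jh)=(\partial_t-1)\,\Omega_J(h,\dot h)\quad\text{for all invariant }h. \tag{3.4}$$

By (2.7), $\Omega_0=a+\dot a$. Taking $h=\partial_Ju_J$ in (3.4) shows that $\Omega_J(\partial_JU_J)=0$.

Define $\zeta(U)=\Omega_J(U-U_J)$. Then $\zeta(U_J)=0$ and $D\zeta(U_J)=\Omega_J$. Let $\mathcal E(\kappa,U)$ be $G+g$ with $\ddot u$ eliminated by (2.13), and set

$$R=D\zeta\cdot\mathcal F-\zeta-m_J(\mathcal E).$$

On vacuum solutions $\mathcal E=0$, so (3.3) holds.

We claim that $R$ and $D_UR$ vanish at all points $(0,U_J)$ and $(\kappa,0)$. For $R$ this is clear. The vanishing of $D_UR$ is (3.4) at the first kind of point and (2.7) at the second, except for the term $m_J(\partial_q(G+g))$. That term is zero, because the equatorial reflection fixes $u_J$ and $h_J$ and reverses $q$. Taylor's theorem in the variables $(\kappa,J,V)$ now gives the bounds. ∎

### 3.3 Proof of Result 1: Existence of the threshold

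**The function $\mathcal Z$.** Fix a large constant $M\ge4c_1$, to be chosen in terms of $\eta$, and then take $r$ small. Let $T_*\le\infty$ be the first time at which $|z|=Mr$. Define

$$\mathcal Z=\zeta(U(0))+\int_0^{T_*}e^{-t}R\,dt. \tag{3.5}$$

By (3.3), $\mathcal Z=e^{-T_*}\zeta(U(T_*))$ if $T_*<\infty$. If $T_*=\infty$, then $\zeta$ and $q=q_0\cosh t$ are bounded, so $Z=0$.

Suppose $T_*<\infty$. At time $T_*$ we have $\zeta=2\,\mathrm{Re}\,z+O(r)$ and $q=\frac12q_0e^{T_*}+O(r)$. The constants do not depend on $M$ once $M^2r\le1$. Hence $z(T_*)=\frac12Ze^{T_*}+O(r)$, and in particular $Z\ne0$. Integrating $|\dot z-z|\le c_1r$ from $T_*$ gives

$$z(t)=\tfrac12Ze^t\big(1+O(M^{-1})\big),\qquad T_*\le t\le T. \tag{3.6}$$

So $T$ is finite. By Lemma 3, $U(T)=U^{z(T)}+O(r)$, and $\kappa(T)\to0$ uniformly as $r\to0$. This proves item 4. The tolerance there can be made as small as we wish by taking $M$ large and $r$ small.

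**Lipschitz dependence.** Constants may now depend on $M$. Take two solutions with $T_*\le T_*'$ and put $Y=U-U'$. On $[0,T_*]$ both solutions are $O(r)$, and Lemma 3 gives $\int(\|V\|+\|V'\|)\lesssim r$.

The difference obeys the equation of Lemma 2 with $n=4$ and $\|\mathcal G\|_4\lesssim(r+\kappa)\|Y\|_4$. Put

$$x_1=|(\zeta-\zeta',q-q')|,\qquad x_2=|\Pi_0Y|+N(\Pi_-Y).$$

The map $U\mapsto(\zeta,q,(1-\Pi_+)U)$ is a local diffeomorphism, so $x_1+x_2$ is comparable to $\|Y\|_4$. Lemmas 2 and 4 give

$$\dot x_1-x_1\lesssim(\|V\|+\|V'\|+\kappa)(x_1+x_2),\qquad\dot x_2\lesssim(r+\kappa)(x_1+x_2).$$

Gronwall's inequality for $\max(x_1,x_2)$ yields $\|Y(t)\|_4\lesssim e^t\|Y(0)\|_4$. By Lemma 4,

$$\int_0^{T_*}e^{-t}|R-R'|\,dt\lesssim r\|Y(0)\|_4 .$$

If $T_*<\infty$, the remaining integral of $e^{-t}R'$ over $[T_*,T_*']$ is $O\big(r^2e^{-T_*}\min(1,T_*'-T_*)\big)$. We have $Mr-|z'(T_*)|\lesssim e^{T_*}\|Y(0)\|_4$. Also $\frac d{dt}|z'|\ge Mr/4$ whenever $|z'|\ge Mr/2$. Consequently

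$$\min(1,T_*'-T_*)\lesssim r^{-1}e^{T_*}\|Y(0)\|_4 ,$$

and this integral is $O(r\|Y(0)\|_4)$ as well.

Finally, $\zeta(U(0))-\mathcal Z_0(d)$ is a smooth function of $d$ which vanishes to second order. This proves the Lipschitz estimate.

**Collapse and expansion.** We use the following known results for $\mathrm{Ric}(g)=g$.

- **(a)** If a compact Cauchy surface has mean curvature at most $-2$, the future timelike curves from it have uniformly bounded length. This is Hawking's theorem with a cosmological constant [17].
- **(b)** There is $r_0>0$ with the following property. Suppose the data on a coordinate ball of radius $4r_0$ are sufficiently close, in a fixed Sobolev norm, to flat expanding de Sitter data. Then all causal geodesics starting in the concentric ball of radius $r_0$ are future complete, and the geometry along them is asymptotically de Sitter (Ringström [18]).
- **(c)** On a closed manifold, having a smooth compact future conformal boundary is an open condition on the data in a sufficiently high Sobolev norm (Friedrich [19]).

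We also use Cauchy stability on compact time intervals [14]. In wave map gauge relative to $g^z$, invariant solutions obey a wave system on $\mathbb R\times\mathbb S^2$ in which $q$ is a smooth parameter. Cauchy stability therefore holds even when the bundle changes. The period of the fibre is irrelevant, since invariant data can be lifted along the fibre and identified with another period.

The metric (2.2) follows a ray from the origin of the $z$-plane. Seen from the origin, the circle $|z+2|=1$ subtends the sector $|\arg(-z)|\le\pi/6$. The slices have mean curvature

$$\sqrt\Phi\;\partial_t\log\big(\sqrt\Phi\,|z|\,|1+z|^2\big).$$

Suppose $|\arg(-z)|<\pi/6$. If $z$ is not real, the ray reaches a simple zero of $\Phi$. If $z$ is real, it reaches $z=-1$, where $\Phi=(3+z)/(3(1+z))$ has a pole. In both cases the mean curvature tends to $-\infty$. By Cauchy stability and (a), all data near those at $|z|=\delta_0$ collapse.

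Suppose $|\arg z|<5\pi/6$. Then $g^z$ exists for all later times, and $\Phi\to\frac13$. The principal curvatures of the slices tend to $1/\sqrt3$. The curvatures of the base and of the connection tend to zero in an orthonormal frame. After the fibre is unwrapped locally, a sufficiently late slice satisfies the hypothesis of (b) around every point. The same then holds for all nearby data. For real $z>0$ the metric $z^{-2}g^z$ extends smoothly to $1/z=0$, so (c) applies when $q_0=0$.

Under the hypothesis of item 1 or item 2, $\arg Z$ lies in a compact subset of the corresponding range, and this subset depends only on $\eta$. One tolerance in item 4 therefore suffices for all these angles. This proves items 1 and 2. Item 3 is proved in Section 3.4. ∎

**Critical data.** For the data (2.14) we have $\partial_\tau\mathcal Z_0=1+O(r)$, and hence

$$\mathcal Z(\tau)-\mathcal Z(\tau')=(1+O(r))(\tau-\tau').$$

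For all $(\mathbf g_0,k_0)$ sufficiently close to $(d\rho^2+\sigma,0)$ there is thus exactly one small zero $\tau_*$. It is a Lipschitz function of $(\mathbf g_0,k_0)$. The development expands for small $\tau>\tau_*$ and collapses for small $\tau<\tau_*$.

### 3.4 Proof of Result 2: Late time behaviour and oscillations

**Convergence.** Let $Z=0$. Then $T_*=\infty$ and $\|U\|\lesssim r$, so $\mathcal R\lesssim r(w+|z|)+re^{-2t}$. Take $c_2$ large and $r$ small. By (3.2), the function $\phi=|z|-w-c_2re^{-2t}$ satisfies $\dot\phi\ge\frac12|z|\ge\frac12\phi$. Since $\phi$ is bounded, it is never positive. Thus

$$|z|\le w+c_2re^{-2t},\qquad\dot w+\tfrac12w\lesssim\mathcal R\lesssim\|U\|w+re^{-2t}.$$

It follows first that $w+|z|+|\dot J|\lesssim re^{-t/3}$. So $J(t)$ has a limit, which we call $J$ from now on, and $\|U\|\lesssim|J|+re^{-t/3}$. Inserting this into the same inequality shows that $V=U-U_J$ is $O(re^{-\gamma t})$. This is (1.3). If the data are invariant under $\rho\mapsto-\rho$, then $u_{1A}\equiv0$ and so $J=0$.

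**Completeness.** Consider a future causal geodesic with tangent $\mathbf v$, and let $\mathsf e=-g(\mathbf v,\partial_t)$. All frame components of $\mathbf v$ are $O(\mathsf e)$, and $dt(\mathbf v)$ is comparable to $\mathsf e$. The momentum $p_\rho=\cosh t\;g(e_1,\mathbf v)$ is conserved. From $\mathcal L_{\partial_t}g=\dot u+2H\vartheta\,g(e_1,\cdot)$ we obtain

$$|d\mathsf e/dt|\lesssim e^{-t/3}(\mathsf e+|p_\rho|).$$

So $\mathsf e$ is bounded, and the affine parameter tends to infinity with $t$. In particular we have constructed the whole future development.

**Oscillations.** Let $\mathcal K'[h]$ be the linearized Gauss curvature of the block $h_{AB}$. It commutes with $L$, vanishes on $l=1$, and equals $-2a(h)$ on $l=0$. Put $\chi=\mathcal K'[u-u_J]$ and

$$\mathcal Q=(|J|+\|V\|)\|V\|+\kappa|J|^2\lesssim r|J|e^{-\gamma t}+r^2e^{-3t/4}.$$

For an Einstein metric, $\mathrm{Kr}=8(|\mathsf S|^2-|\mathsf W|^2)$. Here $\mathsf S$ is the curvature operator restricted to spatial bivectors, and $\mathsf W$ is the magnetic Weyl tensor. Both are determined by $(\kappa,U)$ through the Gauss–Codazzi equations. For (1.1), $\mathsf S=\mathrm{diag}(1,0,0)$, $\mathsf W=0$, and the spheres are totally geodesic. The linearization of $\mathrm{Kr}$ is therefore $16\mathcal K'$, and

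$$\mathrm{Kr}(g)-\mathrm{Kr}(g_J)=16\chi+O(\mathcal Q).$$

Subtract the equations for $g$ and $g_J$, and use (2.7) and (2.6). With $a=a(u-u_J)$ and errors measured in $H^2$, we find

$$\ddot a-a=O(\mathcal Q),\qquad\ddot\chi+H\dot\chi+(L-2)\chi=O(\mathcal Q)\quad(l\ge2). \tag{3.7}$$

Since $a$ is bounded, the first equation gives $a=O(re^{-3t/4}+r|J|e^{-\gamma t})$.

On $l\ge2$, the function $\tilde\chi=\sqrt{2\cosh t}\,\chi$ satisfies

$$\ddot{\tilde\chi}+\big(L-\tfrac94-\tfrac14\mathrm{sech}^2t\big)\tilde\chi=O(e^{t/2}\mathcal Q).$$

The potential $\mathrm{sech}^2t$ is integrable. So the homogeneous propagator and its inverse are uniformly bounded on $H^3\times H^2$. Homogeneous solutions approach solutions of $\ddot{\tilde\chi}+(L-\frac94)\tilde\chi=0$ at the rate $e^{-2t}$, and this correspondence is invertible on each degree.

Split the source according to the two terms in the bound for $\mathcal Q$, and use Duhamel's formula. The second part is integrable. It changes the limiting amplitudes by $O(r^2)$ and leaves a remainder $O(r^2e^{-t/4})$. The first part contributes $O(r|J|te^{(1/2-\gamma)t})$. This proves (1.4) and the statement about $(A_l,B_l)$. ∎

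The amplitudes are in general nonzero. In (2.14) take $k_0=0$, $\tau=\tau_*$ and $\mathbf g_0=d\rho^2+(1+\epsilon Y)\sigma$, where $Y$ is any smooth function on $\mathbb S^2$. These data have $J=0$. To first order, the degree-$l$ part of $\mathbf g_{AB}$ for $l\ge2$ is

$$\frac{l(l+1)}{2(l(l+1)-1)}\,\epsilon Y_l\,\sigma_{AB},$$

where $Y_l$ is the degree-$l$ part of $Y$. So each degree $l\ge2$ present in $Y$ oscillates forever when $\epsilon$ is small.

### 3.5 Proof of Result 3: The data of Beyer, Escobar and Frauendiener

**The data.** Let $\psi$ and $\omega$ be the squared norm and the twist potential of the Killing field. Let $\phi=\epsilon Y_\ell+CY_0$, where now the $Y_l$ are the normalized axisymmetric harmonics. The data of [6] are

$$\psi=\delta^2,\qquad\omega=1-\psi,\qquad\dot\psi=\dot\omega=\phi,$$

where $\delta$ is the solution near $1$ of

$$\Delta_\sigma\delta=2\delta-2-\delta^{-3}\phi^2-3\delta^{-1}|\nabla\delta|^2 .$$

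The orbit space has metric $\delta^{-1}\sigma$, lapse $\delta^{-1/2}$ and second fundamental form $-\frac12\delta^{-5/2}\phi\,\sigma$.

The twist determines the curvature $\mathbf F$ of the circle bundle. On the initial slice it is $\pm\delta^{-7/2}\phi\,\mathrm{vol}_\sigma$. Since $\delta=1+O(\epsilon^2+C^2)$,

$$|q_0|=\frac{|C|}{4\sqrt\pi}+O\big((|\epsilon|+|C|)^3\big),\qquad\mathcal Z=-\frac C{4\sqrt\pi}+O(\epsilon^2+C^2). \tag{3.8}$$

Here we use Result 1 with $r$ comparable to $|\epsilon|+|C|$. If $\epsilon=0\neq C$, or if $|C|/\epsilon^2$ is large, then $|\mathcal Z|\le\frac32|q_0|$ and the solution expands. For $C=O(\epsilon^2)$ we show below that

$$\mathcal Z=-\frac{C+c_\ell\epsilon^2}{4\sqrt\pi}+o(\epsilon^2). \tag{3.9}$$

Result 3 then follows from Result 1, because $x+1\ge\sqrt3|x|$ precisely when $x\in\mathcal I$.

**The area equation.** Use Gaussian coordinates for the $2+1$ quotient metric. Let $\hat k$ be the second fundamental form of the slices, $\hat\theta$ its trace and $\mathcal K$ their Gauss curvature. Write $\sqrt\psi\,\mathbf F_{23}=2\mathsf B$ and $\sqrt\psi\,\mathbf F_{0A}=2\mathsf E_A$ in an orthonormal frame. The fibre component of Einstein's equations is

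$$2\mathcal K+2\partial_t\hat\theta+\hat\theta^2+|\hat k|^2=2+6(\mathsf B^2-|\mathsf E|^2). \tag{3.10}$$

Write the area of a slice as $4\pi+8\pi\hat a$. The Gauss–Bonnet theorem gives

$$\ddot{\hat a}-\hat a=\frac1{8\pi}\int\big(\det\hat k+3\mathsf B^2-3|\mathsf E|^2\big)\,dA. \tag{3.11}$$

Integrating the equation for $\delta$ gives the initial value

$$(\hat a+\dot{\hat a})(0)=-\frac{\epsilon^2}{16\pi}-\frac C{4\sqrt\pi}+O(\epsilon^3). \tag{3.12}$$

**The first-order fields.** Put $m=\lambda-2$. To first order the metric of the slices is $\sigma+\epsilon(\xi Y_\ell\sigma+\upsilon\nabla^2Y_\ell)$. The linearized Gauss curvature $\frac\epsilon2m\xi Y_\ell$ is gauge invariant. By (2.6),

$$\ddot\xi+H\dot\xi+m\xi=0,\qquad\xi(0)=0,\qquad\dot\xi(0)=-1 .$$

We have $\hat\theta=\frac\epsilon2\theta Y_\ell$ with $\theta=2\dot\xi-\lambda\dot\upsilon$ and $\theta(0)=-2$. Equation (3.10) gives $\dot\theta=-m\xi$.

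Write $\mathsf B=\pm\frac\epsilon2\cosh t\;\beta Y_\ell$. The equations $d\mathbf F=0$ and $d(\psi^{3/2}{*\mathbf F})=0$ give

$$\int|\mathsf E|^2=\frac{\epsilon^2\cosh^2t\;\dot\beta^2}{4\lambda},\qquad\ddot\beta+3H\dot\beta+\lambda\beta=0,\qquad\beta(0)=1,\quad\dot\beta(0)=0 .$$

The solution is $\beta=-\dot\xi/\cosh t$, for which $\cosh t\;\dot\beta=m\xi+2H\dot\xi$.

Using $\int\det\nabla^2Y_\ell=\lambda/2$, the right side of (3.11) becomes $\frac{\epsilon^2}{32\pi\lambda}(I_1+I_2)+O(\epsilon^3)$, where

$$I_1=\tfrac12\theta^2+m\theta\dot\xi-m\dot\xi^2,\qquad I_2=3\cosh^2t\,(\lambda\beta^2-\dot\beta^2).$$

Direct differentiation shows that

$$\begin{aligned}e^{-t}I_1&=-\tfrac d{dt}\big[e^{-t}(\tfrac12\theta^2-m\xi\theta)+m\cosh t\,(\dot\xi^2+\xi\dot\xi+m\xi^2)\big],\\e^{-t}I_2&=-\tfrac d{dt}\big[\cosh^3t\,(\dot\beta^2+3\beta\dot\beta+\lambda\beta^2)\big].\end{aligned}$$

Both brackets equal $\lambda$ at $t=0$. Both tend to $mE_\infty$, where $E_\infty=\lim_{t\to\infty}\cosh t\,(\dot\xi^2+\xi\dot\xi+m\xi^2)$.

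With $x=\sinh t$ and $\varsigma=\frac34+\frac i2\nu_\ell$, we have $\xi=-x\,{}_2F_1(\varsigma,\bar\varsigma;\frac32;-x^2)$. By the connection formula at infinity, $x^{1/2}\xi$ is asymptotically a sinusoid in $\nu_\ell\log x$ with amplitude $\sqrt\pi\,|\Gamma(i\nu_\ell)|/|\Gamma(\varsigma)|^2$. Hence

$$E_\infty=\frac{\pi^2\nu_\ell}{\sinh(\pi\nu_\ell)\,|\Gamma(\varsigma)|^4}.$$

Multiply (3.11) by $e^{-t}$, integrate, and add (3.12). As $t\to\infty$, the second-order part of $e^{-t}(\hat a+\dot{\hat a})$ tends to

$$-\frac C{4\sqrt\pi}-\frac{mE_\infty\,\epsilon^2}{16\pi\lambda}=-\frac{C+c_\ell\epsilon^2}{4\sqrt\pi}. \tag{3.13}$$

**Comparison of the gauges.** In the gauge of Section 2, the first-order solution $u^{(1)}$ has degree $\ell\ge2$. By (2.6) it decays like $e^{-t/2}$. For fixed $t$ we therefore have $z(t)=O_t(\epsilon^2)$, so $t<T_*$ for small $\epsilon$. By (3.5) and Lemma 4,

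$$\mathcal Z=e^{-t}(a+\dot a)(t)+O(\epsilon^2e^{-t}),$$

with a constant independent of $t$. The orbit space of the slice has area $4\pi+8\pi a+O(\epsilon^2)$, and this relation may be differentiated once in $t$.

Gaussian time equals $t+\epsilon t_1+O_t(\epsilon^2)$, where $\dot t_1=-\frac12u^{(1)}_{00}$. So $t_1$ is bounded together with its derivatives. The unperturbed spheres are totally geodesic. The change of slicing therefore alters the area by

$$\frac{\epsilon^2}2\int\big(\theta Y_\ell\,t_1-|\nabla t_1|^2\big)+O_t(\epsilon^3).$$

This integral and its time derivative are bounded. It follows that

$$\mathcal Z=e^{-t}(\hat a+\dot{\hat a})(t)+O(\epsilon^2e^{-t})+O_t(\epsilon^3).$$

Divide by $\epsilon^2$, let $\epsilon\to0$, and then let $t\to\infty$. With (3.13) this proves (3.9). ∎

## Appendix: The energy estimate

We prove Lemma 2. Projection onto the degrees $l\le1$ is smoothing, so the projection of $Q(u)Y$ is $O(\|U\|\|Y\|_n)$. This gives the bounds for $\Pi_0$ and $\Pi_+$. On the finite-dimensional part of $X_-$ the eigenvalues are at most $-1$. There we choose a Euclidean norm which $\mathcal A$ contracts at a rate at least $\frac12$.

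Let $(h,h')$ be the part of $Y$ with $l\ge2$. Put $y=L^{n/2}h$ and $p=L^{n/2}(h'+\frac12h)$. Since $n$ is even, $L^{n/2}$ is a differential operator. Its commutators with $\mathsf b^A\nabla_A$ and $\mathsf c^{AB}\nabla_A\nabla_B$ have orders $n$ and $n+1$. Sobolev's product estimates give

$$\dot y=-\tfrac12y+p+\mathcal G_1,\qquad\dot p=-\tfrac12p-(L-\tfrac94)y+\mathsf b^A\nabla_Ap+\mathsf c^{AB}\nabla_A\nabla_By+\mathcal G_2,$$

where $\|\mathcal G_1\|_{H^1}+\|\mathcal G_2\|_{L^2}\lesssim\|U\|\|Y\|_n+\|\mathcal G\|_n$.

Using a positive definite fibre metric and the $L^2$ product, define

$$N_1^2=(p,p)+\big((L-\tfrac94)y,y\big)+(\mathsf c^{AB}\nabla_Ay,\nabla_By).$$

Since $L\ge6$ and $\mathsf c$ is small, $N_1$ is equivalent to the $X^n$ norm. Differentiate in time and integrate by parts. The terms containing $L-\frac94$ and both $y$ and $p$ cancel. The top-order terms containing $\mathsf b$ and $\mathsf c$ leave only the coefficients $\nabla\mathsf b$, $\nabla\mathsf c$ and $\dot{\mathsf c}$, which are $O(\|U\|)$ pointwise. Hence

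$$\tfrac d{dt}N_1^2+N_1^2\lesssim\big(\|U\|\|Y\|_n+\|\mathcal G\|_n\big)N_1 .$$

The sum of $N_1$ and the finite-dimensional norm is the required norm $N$. ∎
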